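\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Singularity of harmonic measure]{Singularity of harmonic measure for quaternionic and octonionic lattices}
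\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every cocompact lattice of a quaternionic hyperbolic space or of the octonionic hyperbolic plane, every random walk with finitely supported admissible step distribution has a harmonic measure which is singular with respect to Lebesgue measure. Equivalently, the entropy is strictly smaller than the drift times the volume growth. This completes the proof of the singularity conjecture of Kaimanovich and Le Prince for admissible walks in the rank one groups with property (T). We show that a density for the harmonic measure would turn a discrete series representation into a non-zero twisted $L^2$-Betti number which is known to vanish.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a symmetric space of negative curvature with a base point $o$, and let $\G$ be a cocompact lattice in its isometry group. A probability measure $\mu$ on $\G$ is \emph{admissible} if every element of $\G$ is a product of elements of $\supp\mu$. Suppose that $\mu$ is admissible and finitely supported. The random walk driven by $\mu$ has an entropy and a drift,
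$$
h=\lim_{j\to\infty}-\frac1j\sum_{x\in\G}\mu^{*j}(x)\log\mu^{*j}(x),\qquad
l=\lim_{j\to\infty}\frac1j\sum_{x\in\G}d(o,xo)\,\mu^{*j}(x),
$$
and these satisfy the fundamental inequality $h\le lQ$, where $Q$ is the exponential volume growth rate of $X$ \cite{Gui}. The question of when such an inequality is an equality goes back to Vershik \cite{Ver}. It is a question about the \emph{harmonic measure} $\nu$, the law of the limit of the walk in the sphere $\partial X$: equality holds precisely when $\nu$ is not singular with respect to Lebesgue measure. Criteria of this kind are due to Blach\`ere, Ha\"issinsky and Mathieu for symmetric walks \cite{BHM}, to Tanaka for non-symmetric walks and word metrics \cite{Tan1}, and to Gekhtman and Tiozzo in the form just stated \cite{GT}.

Lebesgue measure is the harmonic measure of certain walks with infinite support (\cite{Fur}, \cite{CM}). The \emph{singularity conjecture} of Kaimanovich and Le Prince \cite{KL} predicts that $\nu$ is singular whenever the support is finite. We prove it for the two families of spaces whose isometry groups have Kazhdan's property (T). We normalise the curvature to lie in $[-4,-1]$. Then $Q=4n+2$ for the quaternionic space of quaternionic dimension $n$, and $Q=22$ for the octonionic plane.

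\begin{theorem}\label{thm1}
Let $X$ be a quaternionic hyperbolic space of quaternionic dimension $n\ge2$, or the octonionic hyperbolic plane. For every cocompact lattice $\G$ in the isometry group of $X$ and every finitely supported admissible probability measure $\mu$ on $\G$, the harmonic measure $\nu$ is singular with respect to Lebesgue measure on $\partial X$. Moreover $h<lQ$, so that in the visual metric
$$
\dim_H\nu=\frac hl<Q=\dim_H\partial X.
$$
\end{theorem}

The measure $\mu$ need not be symmetric, and $\G$ may have torsion. The proof is completed in Section \ref{Sing}.

Let us describe what was known. For word metrics on hyperbolic groups which are not virtually free, the fundamental inequality is strict by a theorem of Gou\"ezel, Math\'eus and Maucourant \cite{GMM}. Their proof uses that the distance takes integer values. For the metric of $X$, the conjecture is known in the presence of cusps (\cite{GL}, \cite{GT}, \cite{KZ1}). The cocompact case remained open until 2026, when B\'enard \cite{Ben} and Kosenko and Tiozzo \cite{KT} independently settled it for Fuchsian groups. Kosenko and Tiozzo cut the plane along the axis of a hyperbolic element and factorise the Green function through the cut. Bogachev \cite{Bog} introduced von Neumann dimension into this argument, and treated the real hyperbolic lattices which contain a convex cocompact subgroup of codimension one. A group with property (T) has no subgroup of codimension one \cite{NR}, so the lattices of Theorem \ref{thm1} admit no such cut.

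For the spaces of Theorem \ref{thm1}, cocompact lattices were the only remaining case. Non-uniform lattices are covered by \cite{GT} and \cite{KZ1}, and groups of infinite covolume by Kim and Zimmer \cite{KZ2}. We therefore obtain the following.

\begin{theorem}\label{thm2}
Let $X$ be as in Theorem \ref{thm1}. For every Zariski dense discrete group of isometries of $X$, and every finitely supported admissible probability measure on it, the harmonic measure is singular with respect to Lebesgue measure.
\end{theorem}

Our approach replaces the cut by representation theory. Suppose that $\nu$ has a density $\rho$. Stationarity is then a linear relation among finitely many translates of $\rho$. We would like to multiply this relation by polynomial sections of a vector bundle over $\partial X$, which form a finite dimensional representation $V$, and to integrate it against the boundary values of a discrete series representation. Formally, the result is a square summable function $u\colon\G\to V$ with
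\begin{equation}\label{twisted}
u(z)=\sum_{y\in\G}\mu(y)\,V(y)^{-1}u(zy^{-1})\qquad\text{for all }z\in\G.
\end{equation}
For finitely supported $\mu$ such a function must vanish, by the theorem of Boschheidgen and Jaikin-Zapirain on twisted $L^2$-Betti numbers \cite{BJ}.

The difficulty is that the integral need not converge. Even for the most favourable discrete series it asks for one full derivative of $\rho$, whereas $\rho$ is only known to be H\"older continuous with a small exponent. We regularise the integral by a complex parameter $s$. The regularisation depends on the base point, but only through an error which is better by exactly one derivative, and so any H\"older exponent suffices to control the error. The main term is governed by a family of transfer operators. These have coefficients in $\ell^2(\G)$ and are not Fredholm. In place of meromorphic continuation we use the subharmonicity of von Neumann rank, which comes from the work of Brown \cite{Bro}. The discrete series is realised as in the work of Knapp and Wallach \cite{KW}, and the transfer operators are those of Le Page \cite{LeP}, acting on sections of high regularity. We do not treat real and complex hyperbolic lattices here.

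The paper is organised as follows. Section \ref{Pre} collects facts on symmetric spaces, random walks and von Neumann dimension. In Section \ref{Den} we show that a density would be H\"older continuous, and we expand the constant function in its translates. Section \ref{Rep} introduces the two representations and the regularised integral. Section \ref{Tra} studies the transfer operators, and Section \ref{Sing} proves Theorem \ref{thm1}.

\begin{notation}
The letter $C$ stands for a positive constant which is not the same at every occurrence. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. In distances and Gromov products, an element $x\in\G$ stands for the point $xo$. Gromov products $(\cdot|\cdot)$ are based at $o$. Derivatives and H\"older norms on $\partial X$ refer to the round Riemannian metric.
\end{notation}

\section{Preliminary}\label{Pre}

\subsection{Symmetric spaces}

From now on $X$ and $\G$ are as in Theorem \ref{thm1}. Let $G$ be the isometry group of $X$, which is $Sp(n,1)/\{\pm1\}$ or $F_{4(-20)}$. Let $K$ be the stabiliser of $o$, and put $|g|=d(o,go)$. Fix an Iwasawa decomposition $G=KAN$, where $A=\{a_t=\exp tH_0\}$ and $t\mapsto a_to$ has unit speed. The eigenspaces of $\operatorname{ad}H_0$ give a grading $\gf=\gf_{-2}\oplus\dots\oplus\gf_2$. The Lie algebra of $N$ is $\nf=\gf_1\oplus\gf_2$, and we put $\bar N=\exp(\gf_{-1}\oplus\gf_{-2})$. The centraliser $M$ of $A$ in $K$ is connected, and $\partial X=G/MAN=K/M$. We have
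$$
Q=\dim\gf_1+2\dim\gf_2>\dim\nf=\dim\partial X.
$$
The number $Q$ is even and at least $10$, while $\dim\nf$ is odd.

Lebesgue measure $\Leb$ is the $K$-invariant probability measure on $\partial X$. It is Ahlfors $Q$-regular for the visual metric $e^{-(\xi|\eta)}$. If $\xi_0$ is the point fixed by $MAN$, then for bounded $Y_j\in\gf_{-j}$,
\begin{equation}\label{gauge}
e^{-2(\exp(Y_1+Y_2)\xi_0\,|\,\xi_0)}\asymp|Y_1|^2+|Y_2|.
\end{equation}

For $g\in G$ and $k\in K$ we write the Iwasawa decomposition of $gk$ as
$$
gk=(g\cdot k)\,a_{b(g,k)}\,n(g,k).
$$
This defines an action of $G$ on $K$, with
\begin{equation}\label{jac}
\int_Kf(k)\,dk=\int_Kf(g\cdot k)\,e^{-Qb(g,k)}\,dk.
\end{equation}
The cocycle $b(g,k)$ depends on $k$ only through $\xi=kM$, and
$$
b(g,\xi)=|g|-2D(g,\xi),\qquad\text{where }D(g,\xi)=(g^{-1}o\,|\,\xi)\in[0,|g|].
$$
The derivatives in $k$, of any fixed order, of $g\cdot k$, $b(g,k)$ and $\log n(g,k)$ are bounded by $Ce^{C|g|}$. One sees this by writing $g$ as a product of $O(|g|+1)$ elements of a compact set. Let $g^+$ be the endpoint of the ray from $o$ through $go$.

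\begin{lemma}\label{geometry}
Let $g\in G$, $\xi=kM$ and $D=D(g,\xi)$.
\begin{itemize}
\item[(1)] We have $n(g,k)=\exp(Z_1+Z_2)$ with $Z_j\in\gf_j$ and $|Z_j|\le Ce^{jD}$.
\item[(2)] The differential of $g$ on $\partial X$ satisfies $\|g'(\xi)\|\le Ce^{3D-|g|}$.
\item[(3)] If $go\neq o$, then $(g\xi\,|\,g^+)\ge|g|-D$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $n=n(g,k)$ and $b=b(g,k)$. After translation by $k^{-1}$, the rays from $o$ and from $g^{-1}o$ to $\xi$ become $a_to$ $(t\ge0)$ and $n^{-1}a_to$ $(t\ge-b)$. Points with equal parameters lie on the same horosphere, and by hyperbolicity they are at bounded distance when $t=D$. Hence $a_{-D}na_D$ is bounded, which is (1).

The differential is the action of $\operatorname{Ad}(a_bn)$ on $\gf/(\gf_0\oplus\nf)=\gf_{-1}\oplus\gf_{-2}$. Its norm is at most $C(e^{-b}(1+|Z_1|)+e^{-2b})$, and (2) follows. Finally, $(g\xi|g^+)\ge(g\xi|go)=|g|-D$.
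\end{proof}

Put $S_t=\{y\in\G: t\le|y|<t+1\}$. Comparing volumes, we have for all $\xi$ and $0\le d\le t+1$,
\begin{equation}\label{count}
\#\{y\in S_t: D(y,\xi)\ge d\}\le Ce^{Q(t-d)}.
\end{equation}
The group $\G$ has the rapid decay property \cite{Jol}. Applied to the indicator function of $S_t$, it gives
\begin{equation}\label{RD}
\Big\|\sum_{y\in S_t}c(\,\cdot\,y)\Big\|_{\ell^2(\G)}\le C(1+t)^Ce^{Qt/2}\|c\|_{\ell^2(\G)}.
\end{equation}

\subsection{Random walks}

Let $\mu$ be finitely supported and admissible. The harmonic measure $\nu$ is the only probability measure on $\partial X$ with $\nu=\sum_y\mu(y)\,y_*\nu$ \cite{Kai}. In particular $\nu$ does not change if $\mu$ is replaced by a convolution power of $\frac12(\delta_1+\mu)$, which is again finitely supported and admissible.

Let $\Gr(x,y)=\sum_{j\ge0}\mu^{*j}(x^{-1}y)$ be the Green function. We use the following consequence of the Ancona inequalities and of their strong form (\cite{INO}, \cite{Gou}; see \cite[Sections 2.3 and 5.2]{Tan1} and \cite[Section 6]{CT}).

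\begin{theorem}\label{Naim}
The function
$$
\Theta(x,y)=\frac{\Gr(x,y)}{\Gr(x,1)\Gr(1,y)}
$$
extends to a positive continuous function on the complement of the diagonal of $\partial X$ in $(\G\cup\partial X)^2$. For every $\eta\in\G\cup\partial X$, the function $\Theta(\eta,\cdot)$ is locally H\"older continuous on $\partial X\setminus\{\eta\}$. For $x\in\G$,
$$
\frac{dx_*\nu}{d\nu}=\Gr(x,1)\,\Theta(x,\cdot).
$$
\end{theorem}

\subsection{Von Neumann dimension}

The group $\G$ acts on $\ell^2(\G)$ by left translations. A closed invariant subspace $\mathcal V$ of a finite sum of copies of $\ell^2(\G)$ has a dimension $\dim_\G\mathcal V$, which is positive unless $\mathcal V=0$. The equivariant operators on $\mathcal V$ carry a faithful finite trace $\Tr$, and the trace of a projection is the dimension of its range. An equivariant bounded operator $\mathcal V\to\mathcal V'$ has a kernel of dimension at least $\dim_\G\mathcal V-\dim_\G\mathcal V'$. See \cite[Chapter 1]{Luc}.

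Let $R$ be the right regular representation, $(R(y)c)(z)=c(zy)$. The next theorem holds for all sofic groups. It applies to $\G$, which is finitely generated and linear, hence residually finite.

\begin{theorem}[Boschheidgen and Jaikin-Zapirain \cite{BJ}]\label{twist}
Let $V$ be a finite dimensional complex representation of $\G$, not necessarily unitary, and let $a\colon\G\to\C$ be finitely supported. Then
$$
\dim_\G\ker\sum_ya(y)\,V(y)\otimes R(y)=\dim V\cdot\dim_\G\ker\sum_ya(y)R(y).
$$
\end{theorem}

\begin{remark}
For the groups and representations used below, this also follows from the earlier theorem of Jaikin-Zapirain \cite{Jai} that these dimensions are unchanged when an automorphism of $\C$ is applied to the coefficients. Indeed, $\G$ is arithmetic (\cite{Cor}, \cite{GS}), over a totally real field which differs from $\mathbb Q$ by cocompactness. Some Galois conjugate of $V$ is therefore unitary, and a unitary twist is absorbed by the regular representation.
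\end{remark}

A square summable harmonic function vanishes by the maximum principle. Hence Theorem \ref{twist} shows that (\ref{twisted}) has no non-zero solution in $\ell^2(\G;V)$.

We shall move a kernel from one value of a parameter to another by the following lemma, a form of Brown's subharmonicity theorem \cite{Bro}.

\begin{lemma}\label{subharmonic}
Let $\mathcal V$ be as above, and let $\mathcal W$ be a unitary representation of $\G$. Let $\Phi_s\colon\mathcal V\to\mathcal W$ be equivariant bounded operators which depend holomorphically on $s$ near a closed disc $\Delta\subset\C$. If $\ker\Phi_s\ne0$ for all $s$ in an arc of $\partial\Delta$, then $\ker\Phi_s\neq0$ for all $s$ in the interior of $\Delta$.
\end{lemma}

\begin{proof}
Differentiation under the trace gives
$$
\partial_s\partial_{\bar s}\Tr\log(1+\Phi^*\Phi)=\Tr\big((1+\Phi^*\Phi)^{-1}\,\Phi'^*\,(1+\Phi\Phi^*)^{-1}\,\Phi'\big)\ge0.
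$$
Thus $s\mapsto(\log\tau)^{-1}\Tr\log(1+\tau\Phi_s^*\Phi_s)$ is subharmonic for every $\tau\ge2$. These functions are uniformly bounded on $\Delta$. As $\tau\to\infty$ they converge pointwise to $\dim_\G\mathcal V-\dim_\G\ker\Phi_s$, by the spectral theorem. Hence $\dim_\G\ker\Phi_s$ is at least the Poisson integral of its boundary values, and this integral is positive.
\end{proof}

\section{Density of the harmonic measure}\label{Den}

In Sections \ref{Den} to \ref{Sing} \emph{we assume that $\nu$ is not singular with respect to $\Leb$}, and we derive a contradiction. The absolutely continuous part of $\nu$ is stationary and non-zero, so it equals $\nu$. Write $\nu=\rho\Leb$. The density of $x_*\nu$ is
\begin{equation}\label{rhox}
\rho_x(\zeta)=e^{-Qb(x^{-1},\zeta)}\rho(x^{-1}\zeta),\qquad\text{and}\qquad\rho=\sum_y\mu(y)\rho_y.
\end{equation}
The first proposition is a standard regularity statement of Liv\v{s}ic type.

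\begin{proposition}\label{Holder}
The density $\rho$ has a positive H\"older continuous version, and $\Gr(x,y)\asymp e^{-Qd(x,y)}$.
\end{proposition}

\begin{proof}
By Theorem \ref{Naim} and (\ref{rhox}), for every $y\in\G$ and almost every $\zeta$,
\begin{equation}\label{blowup}
e^{Q|y|}\Gr(1,y)\,\Theta(y^{-1},\zeta)\,\rho(\zeta)=e^{2Q(y^{-1}|\zeta)}\rho(y\zeta).
\end{equation}
Let $\xi$ be a Lebesgue point of $\rho$ for the visual metric, with $0<\rho(\xi)<\infty$. Take $y_j\to\xi$ at bounded distance from the ray $[o,\xi)$, such that $y_j^{-1}$ converges to a point $\eta$. A compact subset of $\partial X\setminus\{\eta\}$ is mapped by $y_j$ into the ball of radius $Ce^{-|y_j|}$ about $\xi$, with Jacobian $\asymp e^{-Q|y_j|}$. Hence $\rho(y_j\,\cdot)\to\rho(\xi)$ in measure. Letting $j\to\infty$ in (\ref{blowup}), we find that $\rho$ agrees almost everywhere with a positive multiple of $e^{2Q(\eta|\cdot)}/\Theta(\eta,\cdot)$.

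So $\rho$ is positive and locally H\"older continuous away from $\eta$. Formula (\ref{blowup}), for one $y$ with $y\eta\ne\eta$, shows the same near $\eta$. Finally, evaluate (\ref{blowup}) at a point $\zeta$ with $(y^{-1}|\zeta)=0$ to obtain $\Gr(1,y)\asymp e^{-Q|y|}$.
\end{proof}

Fix $\alpha\in(0,1)$ with $\rho\in C^\alpha$. Then $\|\rho_y\|_{C^\alpha}\le Ce^{C|y|}$. Although $\rho$ may be rough, smooth functions can be built from its translates, with smooth coefficients which decay very fast.

\begin{proposition}\label{expansion}
For every integer $r\geq0$ and every $\kappa>0$ there are $\psi_y\in C^\infty(\partial X)$, $y\in\G$, such that
$$
1=\sum_{y\in\G}\psi_y\rho_y\qquad\text{and}\qquad\sum_{y\in\G}e^{\kappa|y|}\|\psi_y\|_{C^r}<\infty.
$$
\end{proposition}

\begin{proof}
We may assume $\kappa\ge Q$. Fix $L$ large compared with the hyperbolicity constant and the range of $\mu$. For $\xi\in\partial X$ and $t\ge0$, let $p$ be the point of $[o,\xi)$ at distance $t$ from $o$, and put
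$$
O(\xi,t)=\{\zeta\in\partial X:(\zeta|\xi)>t+3L\}.
$$
Start the walk at a point $x$ with $(x|\xi)<t$, and stop it when its Gromov product with $\xi$ first becomes at least $t+L$. Let $c_y\le\Gr(x,y)$ be the probability of stopping at $y$. If $c_y>0$, then $t+L\le(y|\xi)\le t+2L$. Every trajectory converging to a point of $O(\xi,t)$ is stopped, so
\begin{equation}\label{sweep}
\rho_x=\sum_yc_y\rho_y\quad\text{on }O(\xi,t).
\end{equation}
For $\zeta\in O(\xi,t)$ and $c_y>0$, the geodesics $[x,y]$, $[y,\zeta)$ and $[x,\zeta)$ all pass at bounded distance from $p$. By Proposition \ref{Holder},
$$
c_y\rho_y(\zeta)\le Ce^{-2Qd(y,p)}\rho_x(\zeta).
$$
In particular (\ref{sweep}) converges uniformly. Given $\theta\in(0,1)$, there is thus a radius $R_\theta$ such that the terms with $d(y,p)>R_\theta$ add up to at most $\theta\rho_x$. We call these the far terms, and the others the near terms. The same decomposition applies to convergent non-negative combinations of such functions $\rho_x$.

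Fix $\eta\in\partial X$ and a smooth $\chi\colon\partial X\to[0,1]$ which vanishes near $\eta$. Let $x$ run through a sequence such that $x\to\eta$ and $x^{-1}$ converges to some $\eta'$. By (\ref{rhox}), uniformly on $\supp\chi$,
$$
f_x:=e^{Q|x|}\rho_x\longrightarrow f:=\rho(\eta')\,e^{2Q(\eta|\cdot)}.
$$
The limit $f$ is smooth and positive away from $\eta$. Choose $t_0$ with $(x|\xi)<t_0$ for all these $x$ and all $\xi\in\supp\chi$, and put $t_j=t_0+4Lj$.

For each $j\geq0$ take smooth functions $\chi_{j,i}$ with values in $[0,1]$ and with sum $1$ on $\supp\chi$, such that $\chi_{j,i}$ is supported in $O(\xi_{j,i},t_j)$ for some $\xi_{j,i}\in\supp\chi$. Using maximal separated sets of centres, we arrange that $\|\chi_{j,i}\|_{C^r}\le Ce^{Cj}$, and that each support meets a bounded number of supports of the next generation. For $I=(i_0,\dots,i_j)$ put $\chi_I=\chi\,\chi_{0,i_0}\cdots\chi_{j,i_j}$. Then
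$$
\sum_{I=(i_0,\dots,i_j)}\|\chi_I\|_{C^r}\le Ce^{Cj},
$$
with $C$ independent of $\theta$.

Apply (\ref{sweep}) to $f_x$ on the support of each $\chi\chi_{0,i_0}$. Keep the near terms. Split the far terms by the functions $\chi_{1,i_1}$, apply (\ref{sweep}) to them, and continue in this way. This is legitimate. Indeed, if the supports of $\chi_{j,i}$ and $\chi_{j+1,i'}$ meet and $(y|\xi_{j,i})\le t_j+2L$, then $(y|\xi_{j+1,i'})<t_{j+1}$ by hyperbolicity. After generation $j$, the far terms add up to at most $\theta^{j+1}\chi f_x$. Hence
$$
\chi f_x=\sum_{j\ge0}\ \sum_{I=(i_0,\dots,i_j)}\ \sum_yc_{I,y}\,\chi_I\,\rho_y.
$$
Here $y$ lies in a ball of radius $R_\theta$, whose centre depends only on $I$ and is at distance $t_j$ from $o$. On $\supp\chi_I$ we have $0\le c_{I,y}\rho_y\le\theta^jf_x$. As $\rho_y\ge C^{-1}e^{-Q|y|}$, this gives $c_{I,y}\le C_\theta\,\theta^je^{Qt_j}$, uniformly in $x$.

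Choose $\theta$ so small that these upper bounds, multiplied by $e^{\kappa|y|}\|\chi_I\|_{C^r}$, are summable. Pass to a subsequence along which every $c_{I,y}$ converges, and divide the limiting identity by $f$. We obtain an expansion of $\chi$ of the required kind. The constant $1$ is a sum of two such functions $\chi$.
\end{proof}

\section{Discrete series}\label{Rep}

\subsection{Two representations}

Put
$$
s_0=\frac Q2+1.
$$
Choose a Cartan subalgebra of $\gf_\C$ containing $H_0$, and positive roots containing those of $\nf$. Then $H_0$ is the coroot of a root $\beta$. Exactly one simple root $\gamma$ is non-zero on $H_0$, and $\gamma(H_0)=1$. Let $\delta$ be the half sum of the positive roots. In the usual coordinates for the root systems $C_{n+1}$ and $F_4$, we define a weight $\Lambda$ as follows.
$$
\begin{array}{c|c|c}
 & Sp(n,1) & F_{4(-20)}\\ \hline
\beta & (1,1,0,\dots,0) & (1,0,0,0)\\
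\gamma & (0,1,-1,0,\dots,0) & \frac12(1,-1,-1,-1)\\
\delta & (n+1,n,\dots,1) & \frac12(11,5,3,1)\\
\Lambda & (2n+1,1,0,\dots,0) & (6,3,1,1)\\
\Lambda+\delta-\frac Q2\beta & (n+1,-n,n-1,\dots,1) & \frac12(1,11,5,3)
\end{array}
$$
In both cases $\Lambda$ is dominant and lies in the root lattice, and
\begin{equation}\label{weights}
\Lambda(H_0)=s_0,\qquad\langle\Lambda,\gamma^\vee\rangle=1,\qquad\Lambda+\delta-\tfrac Q2\beta\ \text{ is Weyl conjugate to }\delta.
\end{equation}

Let $V$ be the irreducible representation of $G$ with highest weight $\Lambda$, and let $V_j$ be the eigenspace of $H_0$ for the eigenvalue $j$. Put $E=V_{-s_0}$, and let $\pr\colon V\to E$ be the projection. The group $M$ acts irreducibly on $E$ by a representation $\sigma$, and we fix an invariant inner product. The finite dimensional representations of $G$ and of $M$ are self-dual, so $\sigma$ is also the representation of $M$ on $V_{s_0}$.

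By a \emph{section} we mean a function $\phi\colon K\to E$ with $\phi(km)=\sigma(m)^{-1}\phi(k)$ for $m\in M$. For $s\in\C$ and $g\in G$ put
$$
(U_s(g)\phi)(k)=e^{sb(g,k)}\phi(g\cdot k).
$$
Then $g\mapsto U_s(g^{-1})$ is a principal series representation on smooth sections, which we denote by $I_s$. It is the action by left translations when $\phi$ is extended to $G$ by $\phi(ka_tn)=e^{st}\phi(k)$.

\begin{lemma}\label{jets}
The map $v\mapsto\phi_v$, where $\phi_v(k)=\pr(k^{-1}v)$, embeds $V$ in $I_{s_0}$. For every $C^2$ section $\phi$ and every $\eta\in\partial X$ there is $v\in V$ such that $|v|\le C\|\phi\|_{C^2}$ and
$$
|\phi(k)-\phi_v(k)|\le C\|\phi\|_{C^2}\,e^{-2(\xi|\eta)}\qquad\text{for all }\xi=kM.
$$
\end{lemma}

\begin{proof}
The function $g\mapsto\pr(g^{-1}v)$ on $G$ has the required homogeneity, which gives the first assertion.

For the second we may take $\eta=\xi_0$, by $K$-equivariance. In view of (\ref{gauge}) and Taylor's formula on $\bar N$, it suffices to match the value of $\phi$ at $1$ and its first derivatives along $\gf_{-1}$. The value of $\phi_v$ is the component of $v$ in $V_{-s_0}$. The derivatives are given by the natural map $V_{-s_0+1}\to\operatorname{Hom}(\gf_{-1},V_{-s_0})$, and we must show that this map is onto.

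By self-duality, its transpose is the action map $\gf_{-1}\otimes V_{s_0}\to V_{s_0-1}$. Since $\langle\Lambda,\gamma^\vee\rangle=1$, the module $V$ is the quotient of the generalised Verma module induced from $V_{s_0}$ by a submodule with highest weight $\Lambda-2\gamma$. The eigenvalues of $H_0$ on this submodule are at most $s_0-2$. Hence the transpose is injective.
\end{proof}

The next lemma is a case of the realisation of discrete series by Szeg\H{o} kernels \cite{KW}. We deduce it from general facts, so as to avoid a comparison of conventions.

\begin{lemma}\label{Szego}
There are a square integrable irreducible unitary representation $(\pi,\Hc)$ of $G$ and a non-zero continuous intertwining operator $T$ from $I_{s_0-Q}$ to the space of smooth vectors of $\pi$.
\end{lemma}

\begin{proof}
In normalised induction, $I_s$ is induced from $\sigma$ with parameter $-(s+Q/2)$. Thus $I_{s_0-Q}$ has parameter $-1$, and its dual $I_{-s_0}$ is the standard module with parameter $1$. These two representations have the same composition factors. By (\ref{weights}), their infinitesimal character is that of the trivial representation.

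Their $(\gf,K)$-cohomology is given by Kostant's theorem \cite[III.3.3]{BW}. For one of them it is non-zero exactly in two degrees $q$ and $q+1$, and for the other in the degrees $\dim\nf-q$ and $\dim\nf-q+1$. As $\dim\nf$ is odd, they are not isomorphic. So they are reducible.

Take an irreducible submodule of $I_{-s_0}$. It lies in the kernel of the map to the Langlands quotient. Therefore it is tempered, or its Langlands parameter lies in $(0,1)$ \cite[IV.4.13]{BW}. A principal series with infinitesimal character $\delta$ has parameter $\langle w\delta,\beta^\vee\rangle$ for some $w$ in the Weyl group, and this is a non-zero integer. That excludes the second possibility, and also the constituents of unitary principal series. Hence the submodule belongs to the discrete series.

By duality, $I_{s_0-Q}$ has a discrete series quotient at the level of $K$-finite vectors. The quotient map extends continuously to smooth vectors by the Casselman--Wallach theorem \cite{Cas}.
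\end{proof}

\subsection{Averages over spheres}

We work with families $\mathbf f=(f_z)_{z\in\G}$ of functions or of sections, and we put
$$
\|\mathbf f\|_{[a]}=\Big(\sum_z\|f_z\|_{C^a}^2\Big)^{1/2}\qquad(a\ge0).
$$
The group $\G$ acts on families by left translation of the index, and on $\Hc$ through $\pi$. For $c\in\ell^2(\G)$ and a section $F$, we write $c\otimes F$ for the family $(c(z)F)_z$.

Let $\mathcal D$ be the space of smooth sections in $I_{s_0-Q}$ with compact support in the open cell $\bar N\xi_0$. It is stable under $\gf$. For $v\in T\mathcal D$ and a family $\mathbf f$ of scalar functions on $K$, define
$$
A_t^v\,\mathbf f=\sum_{z\in\G}\int_Kf_z(k)\,\pi(zka_t)v\,dk\ \in\Hc .
$$

\begin{lemma}\label{decay}
The following estimates hold for $t\geq0$.
\begin{itemize}
\item[(1)] Let $v$ be a smooth vector and $\Omega\subset G$ a compact set. For all $u\in\Hc$,
$$
\sum_{z\in\G}\Big(\int_K\sup_{g\in\Omega}|\langle\pi(zka_tg)v,u\rangle|\,dk\Big)^2\le C(1+t)^Ce^{-Qt}\|u\|^2.
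$$
\item[(2)] There is an integer $N_0\geq1$ such that $\|\sum_z\pi(z)TF_z\|\le C\|\mathbf F\|_{[N_0]}$ for all families $\mathbf F$ of smooth sections.
\item[(3)] There is $\e\in(0,1/2)$ such that for every $v\in T\mathcal D$,
$$
\|A_t^v\,\mathbf f\|\le C_v\,e^{-(Q/2+\e)t}\,\|\mathbf f\|_{[\alpha]}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
For a compact set $\Omega'$ put $c(y)=\sup_{g\in\Omega'}|\langle\pi(yg)v,u\rangle|$. The Sobolev inequality on a neighbourhood of $\Omega'$, the discreteness of $\G$ and the Schur orthogonality relations give
\begin{equation}\label{sample}
\|c\|_{\ell^2(\G)}\le C\,\mathcal S(v)\|u\|,
\end{equation}
where $\mathcal S$ is a Sobolev norm on smooth vectors. Choose a compact set $\Omega_0$ with $G=\G\Omega_0$, and take $\Omega'=\Omega_0\Omega$. Each $ka_t$ lies in $y\Omega_0$ for some $y$ with $||y|-t|\le C$. For a given $y$, this happens on a set of $k$ of measure at most $Ce^{-Qt}$. So the integral in (1) is at most $Ce^{-Qt}\sum_{||y|-t|\le C}c(zy)$, and (1) follows from (\ref{RD}).

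For (2), expand the $F_z$ in an orthonormal basis $(\varphi_j)$ of eigensections of the Laplacian of $K$. By (\ref{sample}), the operator $c\mapsto\sum_zc(z)\pi(z)T\varphi_j$ on $\ell^2(\G)$ has norm at most $C\mathcal S(T\varphi_j)$. This grows polynomially in $j$, because $T$ is continuous. For $N_0$ large, the decay of the coefficients of the $F_z$ makes the sum over $j$ converge.

For (3), let $v=T\omega$ with $\omega\in\mathcal D$, and put $\omega_t=e^{s_0t}I_{s_0-Q}(a_t)\omega$. On $\bar N$,
\begin{equation}\label{mollifier}
\omega_t(\bar n)=e^{Qt}\omega(a_{-t}\bar na_t).
\end{equation}
Hence $\omega_t$ is bounded in $L^1(K)$. With convolution taken on $K$, we have
\begin{equation}\label{conv}
A_t^v\,\mathbf f=e^{-s_0t}\sum_z\pi(z)\,T(f_z*\omega_t).
\end{equation}
From (1), and from (2) and (\ref{conv}), we obtain the two bounds
$$
\|A_t^v\,\mathbf f\|\le C(1+t)^Ce^{-Qt/2}\|\mathbf f\|_{[0]},\qquad
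\|A_t^v\,\mathbf f\|\le Ce^{-(Q/2+1)t}\|\mathbf f\|_{[N_0]}.
$$
Mollify at scale $e^{-t/(2N_0)}$. This splits $\mathbf f$ as $\mathbf f'+\mathbf f''$ with
$$
\|\mathbf f'\|_{[0]}\le Ce^{-\alpha t/(2N_0)}\|\mathbf f\|_{[\alpha]},\qquad\|\mathbf f''\|_{[N_0]}\le Ce^{t/2}\|\mathbf f\|_{[\alpha]}.
$$
So (3) holds with $\e=\alpha/(4N_0)$.
\end{proof}

\subsection{The regularised integral}

Let $(e_i)$ be a basis of $E$, and fix a non-zero function $\omega\ge0$ in $C_c^\infty(\bar N)$. Let $\omega_i\in\mathcal D$ be the section which equals $\omega e_i$ on $\bar N$, and put $v_i=T\omega_i$. By (\ref{mollifier}), $(\omega_i)_t$ concentrates within distance $Ce^{-t}$ of $M$. We normalise $\omega$ so that the measures $(\omega_i)_t\,dk$ converge to $\sigma(m)^{-1}e_i\,dm$ on $M$. For a smooth section $F=\sum_iF^ie_i$ we then have, in every $C^j$ norm,
\begin{equation}\label{approx}
\sum_iF^i*(\omega_i)_t=F+O(e^{-t}).
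\end{equation}

For a family of sections $\mathbf F=\sum_i\mathbf F^ie_i$ with $\|\mathbf F\|_{[\alpha]}<\infty$, define
$$
L_s\mathbf F=\int_0^\infty e^{st}\sum_iA_t^{v_i}\mathbf F^i\,dt\qquad(\Re s<Q/2).
$$
The operator $L_s$ is bounded, equivariant and holomorphic in $s$. For $y\in\G$ we let $U_s(y)$ act on families by
$$
(\mathbf U_s(y)\mathbf F)_{zy}=U_s(y)F_z .
$$
These operators are equivariant, and $\mathbf U_s(yy')=\mathbf U_s(y')\mathbf U_s(y)$.

The following proposition says that $L_s$ has a pole at $s_0$ on smooth sections, while its failure to be invariant under $\mathbf U_{s-Q}(y)$ is holomorphic there, even on H\"older sections.

\begin{proposition}\label{continuation}
\leavevmode
\begin{itemize}
\item[(1)] Let $F$ be a smooth section. The operator $c\mapsto(s_0-s)L_s(c\otimes F)$ on $\ell^2(\G)$ extends holomorphically to $\Re s<s_0+1$. Its value at $s_0$ is $c\mapsto\sum_zc(z)\pi(z)TF$.
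\item[(2)] For $y\in\G$, the operator $\mathcal E_s^y=L_s-L_s\mathbf U_{s-Q}(y)$ extends holomorphically to $\Re s<s_0+\e$. On every compact subset of this half-plane,
$$
\|\mathcal E_s^y\,\mathbf F\|\le Ce^{C|y|}\|\mathbf F\|_{[\alpha]}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Assertion (1) follows from (\ref{conv}), (\ref{approx}) and Lemma \ref{decay} (2).

For (2), put $\widetilde{\mathbf F}=\mathbf U_{s-Q}(y)\mathbf F$. Then $\|\widetilde{\mathbf F}\|_{[\alpha]}\le Ce^{C|y|}\|\mathbf F\|_{[\alpha]}$. In the integral defining $L_s\mathbf F$, substitute $(y\cdot k,\ t+b(y,k))$ for $(k,t)$. We have
$$
(y\cdot k)\,a_{t+b(y,k)}=yka_tn_t,\qquad n_t=a_{-t}\,n(y,k)^{-1}a_t=\exp(-e^{-t}Z_1-e^{-2t}Z_2),
$$
where $Z_j=Z_j(y,k)$ is as in Lemma \ref{geometry}. By (\ref{jac}),
$$
L_s\mathbf F=\sum_{z,i}\int_K\int_{-b(y,k)}^\infty e^{st}\,\widetilde F_z^i(k)\,\pi(zka_t)\pi(n_t)v_i\,dt\,dk .
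$$
The part of this integral where $t\le|y|$ comes from a subset of $K\times[0,2|y|]$ in the original variables. By Lemma \ref{decay} (1), it is an entire function of $s$ which satisfies the required bound. The same is true of the part of $L_s\widetilde{\mathbf F}$ where $t\le|y|$. What remains of $\mathcal E_s^y\mathbf F$ is
$$
\int_{|y|}^\infty e^{st}\sum_{z,i}\int_K\widetilde F_z^i(k)\,\pi(zka_t)\big(\pi(n_t)v_i-v_i\big)\,dk\,dt .
$$

For $t\ge|y|$ the elements $n_t$ are bounded, by Lemma \ref{geometry} (1). Taylor's formula gives
$$
\pi(n_t)v_i-v_i=-e^{-t}\pi(Z_1)v_i+w_{i}(t,k).
$$
Here $w_i(t,k)$ is an integral of vectors $\pi(g)v'$, with $g$ in a fixed compact set and $v'$ in a fixed finite set of smooth vectors, against a measure of total variation at most $Ce^{C|y|-2t}$. By Lemma \ref{decay} (1), its contribution converges for $\Re s<Q/2+2$, with the required bound.

In the first order term, expand $Z_1(y,k)$ in a basis of $\gf_1$. The coefficients have $C^1$ norm at most $Ce^{C|y|}$, and $\pi(Z)v_i\in T\mathcal D$ for $Z\in\gf_1$. By Lemma \ref{decay} (3), the norm of the integrand in $t$ is at most
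$$
Ce^{C|y|}\,e^{(\Re s-1-Q/2-\e)t}\,\|\mathbf F\|_{[\alpha]}.
$$
This is integrable for $\Re s<s_0+\e$.
\end{proof}

\section{Transfer operators}\label{Tra}

Put $r=Q/2+2$, and let $\Delta$ be the closed disc with diameter $[\frac Q2-\frac12,\ s_0+\frac\e2]$. Let $\Xc$ be the Banach space of families of sections $\boldsymbol\phi$ which are of class $C^r$ as maps from $K$ to $\ell^2(\G;E)$. We regard them as sections of a Hilbert bundle over $\partial X$, and we use the norms
$$
\|\boldsymbol\phi\|_j=\max_{i\le j}\ \sup_{\partial X}|\nabla^i\boldsymbol\phi|,
$$
where $\nabla$ is a $K$-invariant connection. Since $r-2>\frac12\dim\partial X$, the Sobolev inequality, applied to each $\phi_z$, gives
\begin{equation}\label{Sobolev}
\|\boldsymbol\phi\|_{[2]}\le C\|\boldsymbol\phi\|_r.
\end{equation}
The transfer operators
$$
\Pc_s=\sum_y\mu(y)\,\mathbf U_s(y)
$$
are bounded on $\Xc$, equivariant and holomorphic in $s$.

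\begin{lemma}\label{finite}
Replace $\mu$ by a sufficiently high convolution power of $\frac12(\delta_1+\mu)$. Then there are a finite dimensional space $\mathcal F$ of smooth sections and a bounded equivariant operator $\Pi\colon\Xc\to\ell^2(\G;\mathcal F)\subset\Xc$ such that
$$
\|\Pc_s(1-\Pi)\|\le\tfrac12\qquad\text{for all }s\in\Delta.
$$
\end{lemma}

\begin{proof}
The group $G$ acts isometrically on the fibres, apart from the factor $e^{sb}$. By the chain rule,
\begin{equation}\label{LY}
\|\Pc_s\boldsymbol\phi\|_r\le\theta(\mu)\|\boldsymbol\phi\|_r+C_\mu\|\boldsymbol\phi\|_{r-1},
\end{equation}
where
$$
\theta(\mu)=\sup_{s\in\Delta,\ \xi\in\partial X}\ \sum_y\mu(y)\,e^{\Re s\,b(y,\xi)}\|y'(\xi)\|^r.
$$
Let $\mu_0=\frac12(\delta_1+\mu)$. Its Green function is $2\Gr$, so $\mu_0^{*j}(y)\le Ce^{-Q|y|}$ for all $j$. For $t\in\mathbb N$, Lemma \ref{geometry} (2) and (\ref{count}) bound the contribution of $S_t$ to the sum defining $\theta(\mu_0^{*j})$ by
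$$
C\sum_{d=0}^{t}\exp\big(-Qd+\Re s\,(t-2d)+r(3d-t)\big).
$$
The exponent is affine in $d$. It equals $(\Re s-r)t$ at $d=0$, and $(4-\Re s)t$ at $d=t$. Since $Q\ge10$, both values are at most $-t/2$ on $\Delta$. So the contributions of the $S_t$ are summable, uniformly in $j$. As $\mu_0^{*j}(y)\to0$ for each $y$, it follows that $\theta(\mu_0^{*j})\to0$. We may thus assume that $\theta(\mu)\le1/8$.

Let $\Pi$ be left convolution, applied to each $\phi_z$, by a $K$-finite probability density on $K$ which is concentrated near the identity. It takes values in $\ell^2(\G;\mathcal F)$ for a finite dimensional $\mathcal F$. We have $\|(1-\Pi)\boldsymbol\phi\|_r\le2\|\boldsymbol\phi\|_r$. If the density is concentrated enough, then also $C_\mu\|(1-\Pi)\boldsymbol\phi\|_{r-1}\le\frac14\|\boldsymbol\phi\|_r$. Now apply (\ref{LY}).
\end{proof}

We make this replacement once and for all. It does not change $\nu$ or $\rho$, and the results of Sections \ref{Pre} and \ref{Den} apply to the new measure.

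\begin{proposition}\label{injective}
The operator $1-\Pc_{s_0}$ is injective on $\Xc$.
\end{proposition}

\begin{proof}
Suppose that $\Pc_{s_0}\boldsymbol\phi=\boldsymbol\phi$, and write $\mathbf U=\mathbf U_{s_0}$. For all $y\in\G$,
$$
\sum_x\mu(x)\mathbf U(xy)\boldsymbol\phi=\mathbf U(y)\Pc_{s_0}\boldsymbol\phi=\mathbf U(y)\boldsymbol\phi.
$$
So $y\mapsto\mathbf U(y)\boldsymbol\phi$ is harmonic for the walk which multiplies its increments on the left. Let $\mu_t$ be the law of that walk when it first leaves the finite set $\{|y|<t\}$. Then
$$
\boldsymbol\phi=\sum_y\mu_t(y)\,\mathbf U(y)\boldsymbol\phi.
$$
The measure $\mu_t$ is supported on $\{t\le|y|\le t+C\}$, and $\mu_t(y)\le\Gr(1,y)\le Ce^{-Qt}$.

Identify $V$ with its image in $I_{s_0}$. For each $y$, apply Lemma \ref{jets} to every $\phi_z$ at the point $y^+$, and let $\mathbf v^y\in\ell^2(\G;V)$ be the resulting family. For $D=D(y,kM)$, Lemma \ref{geometry} (3) gives
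\begin{align*}
\big|U_{s_0}(y)(\phi_z-v_z^y)(k)\big|
&\le C\|\phi_z\|_{C^2}\,e^{s_0(|y|-2D)}\,e^{-2(|y|-D)}\\
&\le C\|\phi_z\|_{C^2}\,e^{(Q/2-1)|y|}.
\end{align*}
By (\ref{RD}) and (\ref{Sobolev}),
$$
\Big\|\boldsymbol\phi-\sum_y\mu_t(y)\,\mathbf U(y)\mathbf v^y\Big\|_{[0]}\le C(1+t)^Ce^{-t}\|\boldsymbol\phi\|_r.
$$
The sum on the left belongs to $\ell^2(\G;V)$. Letting $t\to\infty$, we conclude that $\boldsymbol\phi\in\ell^2(\G;V)$.

On $V$ the operator $U_{s_0}(y)$ is $V(y)^{-1}$. The equation $\Pc_{s_0}\boldsymbol\phi=\boldsymbol\phi$ is therefore (\ref{twisted}), and $\boldsymbol\phi=0$ by Theorem \ref{twist}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{Sing}

We show that the pole of $L_s$ at $s_0$ is incompatible with Proposition \ref{injective}.

\subsection{Two identities}

Choose a smooth section $F$ with $TF\ne0$. Let $J_s\colon\ell^2(\G)\to\Hc$ be the holomorphic extension of $c\mapsto(s_0-s)L_s(c\otimes F)$ given by Proposition \ref{continuation} (1). Since $J_{s_0}\delta_1=TF$, the closed invariant subspace
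$$
\mathcal C=(\ker J_{s_0})^\perp\subset\ell^2(\G)
$$
is non-zero, and $J_{s_0}$ is injective on it.

Take $(\psi_y)$ from Proposition \ref{expansion}. For $c\in\ell^2(\G)$ and $\boldsymbol\phi\in\Xc$ define
\begin{align*}
B_sc&=\sum_y\mathbf U_s(y)(c\otimes\psi_yF)\ \in\Xc,\\
P_sc&=\sum_y\mathcal E_s^y(c\otimes\rho_y\psi_yF)\ \in\Hc,\\
W_s\boldsymbol\phi&=\sum_y\mu(y)\,\mathcal E_s^y(\rho_y\boldsymbol\phi)\ \in\Hc.
\end{align*}
For $s$ in a compact neighbourhood of $\Delta$ inside the half-plane $\Re s<s_0+\e$, the terms of the first two series have norm at most $Ce^{C|y|}\|\psi_y\|_{C^r}\|c\|$. We choose $\kappa$ larger than the constant in this exponent. By Proposition \ref{continuation} (2) and (\ref{Sobolev}), all three operators are then bounded, equivariant and holomorphic near $\Delta$.

By (\ref{rhox}), we have $\mathbf U_{s-Q}(y)(\rho_y\boldsymbol\phi)=\rho\,\mathbf U_s(y)\boldsymbol\phi$. So for $\Re s<Q/2$,
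$$
L_s(\rho_y\boldsymbol\phi)=L_s\big(\rho\,\mathbf U_s(y)\boldsymbol\phi\big)+\mathcal E_s^y(\rho_y\boldsymbol\phi).
$$
We combine this first with $\rho=\sum\mu(y)\rho_y$, and then with $1=\sum\psi_y\rho_y$. For $s\in\Delta$ with $\Re s<Q/2$, this gives
\begin{equation}\label{two}
L_s\big(\rho\,(1-\Pc_s)\boldsymbol\phi\big)=W_s\boldsymbol\phi,\qquad
L_s(c\otimes F)=L_s(\rho\,B_sc)+P_sc.
\end{equation}

\subsection{The contradiction}

Let $\mathcal V=\ell^2(\G;\mathcal F)\oplus\mathcal C$. For $(\mathbf x,c)\in\mathcal V$, Lemma \ref{finite} allows us to define
$$
\boldsymbol\phi=\big(1-\Pc_s(1-\Pi)\big)^{-1}(\Pc_s\mathbf x+B_sc)\in\Xc.
$$
It satisfies
\begin{equation}\label{Schur}
(1-\Pc_s)\boldsymbol\phi=B_sc+\Pc_s(\mathbf x-\Pi\boldsymbol\phi).
\end{equation}
Define $\Phi_s\colon\mathcal V\to\ell^2(\G;\mathcal F)\oplus\Hc$ by
$$
\Phi_s(\mathbf x,c)=\Big(\mathbf x-\Pi\boldsymbol\phi,\ \ J_sc-(s_0-s)(W_s\boldsymbol\phi+P_sc)\Big).
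$$
This operator is bounded, equivariant and holomorphic near $\Delta$.

Let $s\in\Delta$ with $\Re s<Q/2$. The first component of $\Phi_s$ maps $\mathcal V$ to $\ell^2(\G;\mathcal F)$, so its kernel has dimension at least $\dim_\G\mathcal C>0$. On this kernel, $(1-\Pc_s)\boldsymbol\phi=B_sc$ by (\ref{Schur}). Then (\ref{two}) gives
$$
L_s(c\otimes F)=W_s\boldsymbol\phi+P_sc,
$$
which says that the second component vanishes as well. Hence $\ker\Phi_s\ne0$ on an arc of $\partial\Delta$.

The point $s_0$ is interior to $\Delta$. By Lemma \ref{subharmonic}, there is a non-zero $(\mathbf x,c)\in\ker\Phi_{s_0}$. The second component reads $J_{s_0}c=0$, so $c=0$. The first component and (\ref{Schur}) then give $(1-\Pc_{s_0})\boldsymbol\phi=0$. By Proposition \ref{injective} we have $\boldsymbol\phi=0$, and so $\mathbf x=\Pi\boldsymbol\phi=0$. This is a contradiction.

Therefore $\nu$ is singular with respect to Lebesgue measure. The criterion of \cite{GT}, applied to the original step distribution, gives $h<lQ$. Finally, $\dim_H\nu=h/l$ by \cite{Tan2}. This proves Theorem \ref{thm1}. \qed

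\begin{thebibliography}{GMM}

\bibitem[Ben]{Ben} B\'enard T., {\it Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$}, arXiv:2609.17506 (2026).

\bibitem[BHM]{BHM} Blach\`ere S., Ha\"issinsky P., Mathieu P., {\it Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 44}, 683--721 (2011).

\bibitem[Bog]{Bog} Bogachev N., {\it Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357 (2026).

\bibitem[BW]{BW} Borel A., Wallach N., {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., Providence, 2000.

\bibitem[BJ]{BJ} Boschheidgen J., Jaikin-Zapirain A., {\it Twisted $L^2$-Betti numbers of sofic groups}, arXiv:2201.03268 (2022).

\bibitem[Bro]{Bro} Brown L. G., {\it Lidskii's theorem in the type II case}, Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. {\bf 123}, 1--35 (1986).

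\bibitem[CT]{CT} Cantrell S., Tanaka R., {\it Invariant measures of the topological flow and measures at infinity on hyperbolic groups}, arXiv:2206.02282 (2022).

\bibitem[Cas]{Cas} Casselman W., {\it Canonical extensions of Harish-Chandra modules to representations of $G$}, Canad. J. Math. {\bf 41}, 385--438 (1989).

\bibitem[CM]{CM} Connell C., Muchnik R., {\it Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces}, Geom. Funct. Anal. {\bf 17}, 707--769 (2007).

\bibitem[Cor]{Cor} Corlette K., {\it Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. {\bf 135}, 165--182 (1992).

\bibitem[Fur]{Fur} Furstenberg H., {\it Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics, Vol. 1, Dekker, New York, 1971, 1--63.

\bibitem[GT]{GT} Gekhtman I., Tiozzo G., {\it Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. {\bf 373}, 2949--2980 (2020).

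\bibitem[Gou]{Gou} Gou\"ezel S., {\it Martin boundary of random walks with unbounded jumps in hyperbolic groups}, Ann. Probab. {\bf 43}, 2374--2404 (2015).

\bibitem[GMM]{GMM} Gou\"ezel S., Math\'eus F., Maucourant F., {\it Entropy and drift in word hyperbolic groups}, Invent. Math. {\bf 211}, 1201--1255 (2018).

\bibitem[GS]{GS} Gromov M., Schoen R., {\it Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES {\bf 76}, 165--246 (1992).

\bibitem[Gui]{Gui} Guivarc'h Y., {\it Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire}, Ast\'erisque {\bf 74}, 47--98 (1980).

\bibitem[GL]{GL} Guivarc'h Y., Le Jan Y., {\it Asymptotic winding of the geodesic flow on modular surfaces and continued fractions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 26}, 23--50 (1993).

\bibitem[INO]{INO} Izumi M., Neshveyev S., Okayasu R., {\it The ratio set of the harmonic measure of a random walk on a hyperbolic group}, Israel J. Math. {\bf 163}, 285--316 (2008).

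\bibitem[Jai]{Jai} Jaikin-Zapirain A., {\it The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. {\bf 29}, 464--538 (2019).

\bibitem[Jol]{Jol} Jolissaint P., {\it Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. {\bf 317}, 167--196 (1990).

\bibitem[Kai]{Kai} Kaimanovich V. A., {\it The Poisson formula for groups with hyperbolic properties}, Ann. of Math. {\bf 152}, 659--692 (2000).

\bibitem[KL]{KL} Kaimanovich V. A., Le Prince V., {\it Matrix random products with singular harmonic measure}, Geom. Dedicata {\bf 150}, 257--279 (2011).

\bibitem[KZ1]{KZ1} Kim D. M., Zimmer A., {\it Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity}, arXiv:2505.16556 (2025).

\bibitem[KZ2]{KZ2} Kim D. M., Zimmer A., {\it A note on the singularity conjecture for infinite covolume discrete subgroups}, preprint.

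\bibitem[KW]{KW} Knapp A. W., Wallach N. R., {\it Szeg\"o kernels associated with discrete series}, Invent. Math. {\bf 34}, 163--200 (1976).

\bibitem[KT]{KT} Kosenko P., Tiozzo G., {\it Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115 (2026).

\bibitem[LeP]{LeP} Le Page \'E., {\it Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. {\bf 928}, Springer, 1982, 258--303.

\bibitem[Luc]{Luc} L\"uck W., {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, Berlin, 2002.

\bibitem[NR]{NR} Niblo G. A., Roller M. A., {\it Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc. {\bf 126}, 693--699 (1998).

\bibitem[Tan1]{Tan1} Tanaka R., {\it Hausdorff spectrum of harmonic measure}, Ergodic Theory Dynam. Systems {\bf 37}, 277--307 (2017).

\bibitem[Tan2]{Tan2} Tanaka R., {\it Dimension of harmonic measures in hyperbolic spaces}, Ergodic Theory Dynam. Systems {\bf 39}, 474--499 (2019).

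\bibitem[Ver]{Ver} Vershik A. M., {\it Dynamic theory of growth in groups: entropy, boundaries, examples}, Russian Math. Surveys {\bf 55}, 667--733 (2000).

\end{thebibliography}
\end{document}
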